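\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[a4paper, margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=magenta]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{remark}{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\Greedy}{\textsc{Greedy}}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\err}{err}

\title{Boosting greedy set cover by sampling: \\ beyond the harmonic bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

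\begin{document}
\maketitle

\begin{abstract}
We study weighted set cover with sets of size at most $k$.
The greedy algorithm has approximation ratio $H_k=\ln k+O(1)$, and the same number bounds the integrality gap of the standard linear program.
Both facts date from the 1970s.
Later algorithms save an additive constant for unit weights, and an amount tending to zero for general weights.
We prove that the saving can be made unbounded.
Our algorithm rounds a fractional cover independently and hands the uncovered elements to the greedy algorithm.
We show the following:
\begin{itemize}
    \item The algorithm has ratio $\ln k-\Omega(\log\log\log k)$ for arbitrary weights, relative to the fractional cover. Hence $H_k$ is not optimal up to an additive constant, either as an approximation ratio or as a bound on the integrality gap.
    \item For this rounding procedure, $\log\log\log k$ is the true order of the saving.
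\end{itemize}
The analysis loosely resembles the sampling strategy with which [Mitrovi\'c and Sheu, arXiv:2503.01147] boost a weak matching oracle.
\end{abstract}

\section{Introduction}
An instance of \emph{weighted $k$-set cover} consists of a universe $V$ of $n$ elements and a family $\cF$ of subsets of $V$.
Each $S\in\cF$ has at most $k$ elements and a weight $w_S>0$.
The task is to find a subfamily of minimum weight whose union is $V$.
The greedy algorithm approximates the optimum within $H_k=1+\frac12+\dots+\frac1k$, even when it is compared with the best fractional cover~\cite{Joh74,Ste74,Lov75,Chv79}.

The leading term of this guarantee is optimal.
Building on Feige~\cite{Fei98}, Trevisan~\cite{Tre01} proved that a ratio of $\ln k-O(\log\log k)$ is NP-hard to attain.
The lower-order term has been studied for three decades.
For unit weights, a sequence of local search algorithms reached $H_k-0.6402+O(1/k)$~\cite{FY11}.
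For general weights, the best ratio we are aware of is $H_k-\Omega(\log^2k/k)$, due to Gupta, Lee, and Li~\cite{GLL23}, who ask where between the upper and the lower bound the truth lies.

All of these ratios are $\ln k-O(1)$ or larger.
They therefore leave the following question open, already for unit weights:
\emph{Is the harmonic bound optimal up to an additive constant?}
We show that it is not.

\subsection{Our results}
A \emph{fractional cover} is a vector $x\in\mathbb{R}_{\ge0}^{\cF}$ with $\sum_{S\ni e}x_S\ge1$ for every $e\in V$.
We write $\cost(x)=\sum_Sw_Sx_S$.
Our main result concerns Algorithm~\ref{alg:main}, whose running time is polynomial in the input size regardless of $k$.

\begin{algorithm}[h]
\begin{algorithmic}[1]
\Statex \textbf{Input:} an instance $(V,\cF,w)$, a fractional cover $x$, and a duration $T\ge0$
\Statex \textbf{Output:} a cover of $V$
\State buy each $S\in\cF$ independently with probability $1-\exp(-Tx_S)$
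\State $R\gets$ the elements that are not yet covered
\State cover $R$ with \Greedy{} (Section~\ref{sec:greedy})
\State \Return all sets bought
\end{algorithmic}
\caption{Sampling followed by one call to \Greedy.}
\label{alg:main}
\end{algorithm}

\begin{theorem}\label{thm:main}
There is a constant $k_0$ such that the following holds for all $k\ge k_0$.
Let $x$ be a fractional cover with $\sum_Sw_Sx_S|S|\le k\cdot\cost(x)$; this holds in particular when all sets have size at most $k$.
Let $L=\lfloor(\ln\ln k-1)^{1/11}\rfloor$ and $T=\ln(k/L)$.
Then Algorithm~\ref{alg:main} returns a cover of expected weight at most
\[
    \Bigl(\ln k-\tfrac1{11}\ln\ln\ln k+23\Bigr)\cdot\cost(x).
\]
\end{theorem}

Table~\ref{table:ratios} compares this with earlier guarantees.
Section~\ref{sec:applications} derives the consequences for approximation, for the integrality gap, and for the domination number of a graph.

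\begin{table}[h]
\centering
\small
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|c|c|}
\hline
Reference & Approximation ratio & Weights \\ \hline
\cite{Joh74,Lov75} & $H_k$ & unit \\ \hline
\cite{DF97} & $H_k-1/2$ & unit \\ \hline
\cite{FY11} & $H_k-0.6402+O(1/k)$ & unit \\ \hline
\cite{Chv79} & $H_k$ & general \\ \hline
\cite{HL05} & $H_k-\Omega(1/k^8)$ & general \\ \hline
\cite{GLL23} & $H_k-\Omega(\log^2k/k)$ & general \\ \hline
\textbf{this work}, Theorem~\ref{thm:main} & $H_k-\Omega(\log\log\log k)$ & general \\ \hline
\end{tabular}
\caption{Approximation ratios for $k$-set cover as $k\to\infty$.}
\label{table:ratios}
\end{table}

Our second result shows that the triple logarithm does not come from slack in the analysis.

\begin{theorem}\label{thm:tight}
For every sufficiently large integer $k$ and every $T\ge0$, there are a unit-weight instance with sets of size at most $k$ and a fractional cover $x$ on which the expected weight of the output of Algorithm~\ref{alg:main} is at least $(\ln k-\ln\ln\ln k-O(1))\cdot\cost(x)$.
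\end{theorem}

\begin{remark}
Theorem~\ref{thm:main} is asymptotic.
It improves on $H_k$ only for astronomically large $k$, and we have not optimized its constants.
It also does not determine the approximation threshold completely: unless $\mathrm{P}=\mathrm{NP}$ (or $\mathrm{NP}\subseteq\mathrm{BPP}$, for randomized algorithms), the saving over $\ln k$ is $O(\log\log k)$, while we attain $\Omega(\log\log\log k)$.
Theorem~\ref{thm:tight} applies only to our rounding procedure.
\end{remark}

\subsection{Related work}

\paragraph{Improvements on the greedy algorithm.}
The algorithms for unit weights~\cite{GHY93,DF97,Lev08,ACK09,FY11} cover the last few elements of each set by matching or set packing.
Weights disrupt this plan, because sets of different weights become small at different times.
The weighted algorithms instead use a greedy rule with withdrawals~\cite{HL05} or non-oblivious local search~\cite{GLL23}.
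Weighted set packing has seen recent progress, e.g.,~\cite{ST26,TZ26}, but we use no packing subroutine.
Slav\'ik~\cite{Sla97} showed that the ratio of the unweighted greedy algorithm is $\ln n-\ln\ln n+\Theta(1)$.
That bound is in terms of $n$; in terms of $k$, the ratio $H_k$ is tight for the greedy algorithm.

\paragraph{Rounding and the nibble.}
Independent rounding followed by a repair step is a standard method~\cite{RT87,AS16}, with refinements for covering problems in, e.g.,~\cite{Sri99,SS12}.
Our contribution lies in the analysis of the repair step.
When $k$ is fixed and the codegrees of the fractional cover tend to zero, the R\"odl nibble gives a cover of nearly the fractional size~\cite{Rod85,PS89,Kah96}.
Small codegrees are also the source of our gain, but we assume nothing about the codegrees of the input.

\paragraph{Boosting frameworks.}
Boosting an approximation algorithm by calling it on suitably chosen sub-instances is a well-developed approach for matchings~\cite{McG05,FMU22,MS25}.
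Our analysis loosely resembles the proof strategy of Mitrovi\'c and Sheu~\cite{MS25}, as Section~\ref{sec:overview} explains.
Their paper does not treat covering, and we do not invoke any of its theorems.

\paragraph{Borrowed tools.}
The stability of a strongly concave program under changes to its input is a standard fact~\cite{BE02}; see~\cite{KY23} for regularization in stable graph algorithms.
Our planting operation is the usual coupling of the Chen--Stein method~\cite{BHJ92}.
We choose a good scale by an energy increment argument, as in the proof of Szemer\'edi's regularity lemma.

\subsection{Paper organization}
Section~\ref{sec:overview} outlines the proof, and Section~\ref{sec:prelim} sets up the sampling process.
Section~\ref{sec:greedy} recalls the one property of \Greedy{} that we need.
Section~\ref{sec:core} proves our main technical theorem, from which Section~\ref{sec:boost} derives Theorem~\ref{thm:main}.
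Applications are in Section~\ref{sec:applications}, and the proof of Theorem~\ref{thm:tight} is in Appendix~\ref{sec:tight}.

\section{Overview of our approach}\label{sec:overview}

\paragraph{An analogy with matching.}
The dynamic framework of~\cite{MS25} has only a weak oracle, which works on induced subgraphs.
It makes this oracle sufficient by running it on a random sample.
A useful configuration is preserved in the sample with small probability.
However, there are many such configurations and they have limited dependence, so enough of them are preserved.
Whatever the argument misses is declared \emph{contaminated} and charged separately in the analysis.
The arcs are also split into classes, which are handled one at a time.

In our setting, \Greedy{} plays a role similar to that of the weak oracle.
After sampling for time $T=\ln(k/L)$, a set has at most $L$ uncovered elements in expectation.
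The usual analysis charges another $\ln L\cdot\cost(x)$ for covering them.
We show that on this random induced sub-instance, \Greedy{} pays only $O(\cost(x))$.

\paragraph{Preserved configurations.}
Consider the elements that are still uncovered when the price paid by \Greedy{} passes $\lambda$.
No set of weight at most $L\lambda$ contains more than $L$ of them.
So, for each weight class, we need to bound the largest set of uncovered elements that meets every set of the class at most $L$ times.
We show that such a subset meets an \emph{average} set only $O(1)$ times.
The reason is that a denser subset would contain a rare configuration, namely too many elements of one set.

\paragraph{Our handling of dependence.}
In~\cite{MS25}, the structures are small and disjoint, which gives a dependency graph of bounded degree.
No such graph exists here, for two reasons.

First, the largest subset depends on the whole sample.
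We replace it by the optimum $\pi$ of a strongly concave relaxation.
Forcing one element to survive the last $u$ time units moves $\pi$ by $O(Lu)$ in expected squared norm.
This has little effect on the elements whose codegree with the forced one is far below $1/u$.

Second, the codegrees of the input are arbitrary.
Pairs of large codegree inside a set $S$ make the conditional expected number of its survivors fluctuate.
That number is a martingale, so after truncation its total fluctuation is bounded.
Among polynomially many (in $L$) choices of $u$, one therefore leaves few sets with many such pairs.
These are our contaminated sets.
Consecutive choices of $u$ differ by a factor $\exp(\mathrm{poly}(L))$, so we need $T\ge\exp(\mathrm{poly}(L))$.
Since $T\approx\ln k$, the saving $\ln L$ is of order $\log\log\log k$.

\section{Preliminaries}\label{sec:prelim}
Let $\cC$ be a finite family of subsets of a finite set $W$, with \emph{rates} $x_S\ge0$.
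Families are indexed, so two members may be equal as sets.
The \emph{degree} of $e\in W$ and the \emph{codegree} of $e,f\in W$ are
\[
    d(e)=\sum_{S\in\cC:\,e\in S}x_S,\qquad d(e,f)=\sum_{S\in\cC:\,e,f\in S}x_S .
\]
In particular, $d(e,e)=d(e)$.
For $\pi\in\mathbb{R}^W$ we write $\pi(S)=\sum_{e\in S}\pi_e$, and $\|\cdot\|$ is the Euclidean norm.

\begin{definition}[Samples and survivors]
In a \emph{sample of duration $u$}, each $S\in\cC$ arrives according to an independent Poisson process of rate $x_S$ during a time interval of length $u$.
We identify the sample with the multiset $\omega$ of arrivals.
An element \emph{survives} $\omega$ if it lies in no set of $\omega$.
\end{definition}

An element $e$ survives with probability $\exp(-u\,d(e))$.
The sets bought in the first line of Algorithm~\ref{alg:main} are distributed as the sets appearing in a sample of duration $T$.

\begin{definition}[Planting]
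For $A\subseteq W$, the sample $\omega^A$ is obtained from $\omega$ by deleting every set that meets $A$.
We say that $A$ is \emph{planted}, and write $\omega^e$ for $\omega^{\{e\}}$.
\end{definition}

\begin{lemma}\label{lem:plant}
Let $\omega$ be a sample of duration $u$ and let $p_e=\exp(-u\,d(e))$.
For every $A\subseteq W$ and every collection $\cE$ of samples,
\[
    \Bigl(\prod_{e\in A}p_e\Bigr)\Pr[\omega^A\in\cE]\;\le\;\Pr[\omega\in\cE\text{ and all of $A$ survives }\omega].
\]
Equality holds when $|A|=1$.
\end{lemma}
\begin{proof}
Different sets arrive independently.
Hence, conditioned on all of $A$ surviving, $\omega$ has the same law as $\omega^A$ has unconditionally.
The conditioning event has probability $\exp(-u\sum_{S:S\cap A\ne\emptyset}x_S)$.
This is at least $\prod_{e\in A}p_e$, with equality when $|A|=1$.
\end{proof}

\section{Review of the greedy algorithm}\label{sec:greedy}
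\Greedy{} receives a set $R\subseteq V$.
While the set $U\subseteq R$ of uncovered elements is nonempty, it buys a set $S$ minimizing $w_S/|S\cap U|$, breaking ties by index.
This ratio is the \emph{price} of each newly covered element.
For $\lambda>0$, let $U_\lambda$ be the set of elements of $R$ whose price exceeds $\lambda$.
The next lemma is the core of the classical analysis~\cite{Chv79}.

\begin{lemma}\label{lem:greedy}
The sets bought by \Greedy{} have total weight $\int_0^\infty|U_\lambda|\,d\lambda$.
Moreover, $|S\cap U_\lambda|<w_S/\lambda$ for all $S\in\cF$ and $\lambda>0$.
\end{lemma}
\begin{proof}
The total weight is the sum of the prices, which equals the integral.
The ratio of a set can only grow, so prices are nondecreasing over time.
Thus a nonempty $U_\lambda$ is exactly the uncovered set at the first iteration whose minimum ratio exceeds $\lambda$.
At that iteration, every $S$ meeting $U_\lambda$ has $w_S/|S\cap U_\lambda|>\lambda$.
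\end{proof}

\section{Sparse subsets of the survivors}\label{sec:core}
This section involves no weights.
Let $W$, $\cC$, and $x$ be as in Section~\ref{sec:prelim}.

\begin{definition}[Sparse set]
A set $U\subseteq W$ is \emph{$L$-sparse} if $|U\cap S|\le L$ for all $S\in\cC$.
For $R\subseteq W$, let $\alpha_L(R)$ be the largest size of an $L$-sparse subset of $R$.
\end{definition}

\begin{theorem}\label{thm:core}
Let $L\ge1000$ be an integer and let $T\ge\exp(L^{11})$.
Suppose that $d(e)\ge1/2$ for all $e\in W$.
Let $R$ be the set of survivors of a sample of duration $T$, and let $\mu_S=\E|S\cap R|$.
Then
\[
    \E[\alpha_L(R)]\le\sum_{S\in\cC}x_S\Bigl(4+\frac{16\mu_S}{L}\Bigr).
\]
\end{theorem}

When $\mu_S\approx L$, this is smaller by a factor of order $L$ than the bound $2L\sum_Sx_S$ given by double counting.

\subsection{Notation}
We fix
\[
    r=2L^2+1,\qquad\gamma=\frac1{2Lr},\qquad\Gamma=(2r)^{r+5},\qquad J=2L^4r^2 .
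\]
We have $J\le18L^8$ and $\ln(\Gamma+1)\le(r+6)\ln(2r)\le3L^2\ln(6L^2)$.
Since $54\ln(6L^2)\le L$ for $L\ge1000$, it follows that
\begin{equation}\label{eq:scales}
    (\Gamma+1)^J\le\exp(L^{11})\le T .
\end{equation}
For $\tau\in[0,T]$, let $R_\tau$ be the set of elements that survive the arrivals up to time $\tau$, so that $R=R_T$.
Let $p_e(\tau)=\exp(-(T-\tau)\,d(e))$ be the probability that an element $e\in R_\tau$ survives the remaining arrivals.

\subsection{A stable relaxation}
For $Q\subseteq W$, let $P(Q)$ be the polytope of vectors $y\in[0,1]^W$ that vanish outside $Q$ and satisfy $y(S)\le L$ for all $S\in\cC$.
Let $\pi[Q]$ be the unique maximizer over $P(Q)$ of
\[
    \Phi(y)=\sum_{e\in W}\Bigl(y_e-\frac{y_e^2}2\Bigr).
\]

\begin{lemma}\label{lem:relax}
For every $Q\subseteq W$, we have $\alpha_L(Q)\le4\sum_Sx_S\,\pi[Q](S)$.
\end{lemma}
\begin{proof}
Let $\pi=\pi[Q]$ and let $U\subseteq Q$ be $L$-sparse.
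Then $\one_U\in P(Q)$.
Using $d(e)\ge1/2$, we get
\[
    \frac{|U|}2=\Phi(\one_U)\le\Phi(\pi)\le\sum_e\pi_e\le2\sum_ed(e)\pi_e=2\sum_Sx_S\,\pi(S).\qedhere
\]
\end{proof}

\begin{lemma}[Stability]\label{lem:stable}
If $Q\subseteq Q'$ and $Q'\setminus Q$ is covered by $h$ sets of $\cC$, then $\|\pi[Q']-\pi[Q]\|^2\le2Lh$.
\end{lemma}
\begin{proof}
Let $\pi=\pi[Q]$ and $\pi'=\pi[Q']$.
Since $\pi\in P(Q')$, the optimality of $\pi'$ gives $\langle\nabla\Phi(\pi'),\pi-\pi'\rangle\le0$.
Expanding the quadratic $\Phi$ around $\pi'$ yields $\Phi(\pi)\le\Phi(\pi')-\frac12\|\pi-\pi'\|^2$.

Next, set the coordinates of $\pi'$ outside $Q$ to zero.
The resulting vector lies in $P(Q)$, and $\Phi$ decreases by at most $\pi'(Q'\setminus Q)\le Lh$.
Hence $\Phi(\pi)\ge\Phi(\pi')-Lh$.
The two inequalities prove the lemma.
\end{proof}

\subsection{Contaminated sets}
For $u\in[1,T]$, we split the sample into a \emph{first stage} $[0,T-u]$ and a \emph{final stage} $(T-u,T]$.

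\begin{definition}[Close pairs and contaminated sets]\label{def:contaminated}
Fix $u\in[1,T]$ and write $p_e=p_e(T-u)$.
An ordered pair $(e,f)$ is \emph{close} if $d(e,f)\ge1/(\Gamma u)$, and \emph{far} otherwise.
For $S\in\cC$, let
\[
    m_S=\sum_{e\in S\cap R_{T-u}}p_e,\qquad
    \kappa_S=\sum_{\substack{e,f\in S\cap R_{T-u}\\(e,f)\text{ close}}}p_ep_f .
\]
The set $S$ is \emph{contaminated} if $m_S>L^2$ or $\kappa_S>1/r^2$, and \emph{clean} otherwise.
\end{definition}

Every pair $(e,e)$ is close, because $d(e,e)\ge1/2$.
Contamination is determined by the first stage, and $\E[m_S]=\mu_S$.

\begin{lemma}\label{lem:contaminated}
There is a deterministic choice of $u\in[1,T]$ for which
\[
    \sum_Sx_S\Pr[S\text{ is contaminated}]\le\frac2{L^2}\sum_Sx_S\mu_S .
\]
\end{lemma}
\begin{proof}
Fix $S\in\cC$ and consider
\[
    X_\tau=\sum_{e\in S\cap R_\tau}p_e(\tau).
\]
This is the conditional expectation of $|S\cap R|$ given the arrivals up to time $\tau$.
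It is therefore a bounded nonnegative martingale with $X_0=\mu_S$.
It increases continuously between arrivals, and its jumps go downward.
Let $\sigma_S$ be the first time at which $X_\tau\ge L^2$, with $\sigma_S=\infty$ if there is none.
By Doob's maximal inequality,
\begin{equation}\label{eq:doob}
    \Pr[\sigma_S\le T]\le\mu_S/L^2 .
\end{equation}

\paragraph{Step 1: The total fluctuation is bounded.}
A set $S'$ arrives at rate $x_{S'}$ and then lowers $X$ by the sum of $p_e(\tau)$ over the current survivors $e\in S\cap S'$.
So the predictable quadratic variation of $X$ has density
\[
    q_\tau=\sum_{S'\in\cC}x_{S'}\Bigl(\sum_{e\in S\cap S'\cap R_\tau}p_e(\tau)\Bigr)^2
          =\sum_{e,f\in S\cap R_\tau}d(e,f)\,p_e(\tau)\,p_f(\tau);
\]
that is, $X_\tau^2-\int_0^\tau q_s\,ds$ is a martingale.
We claim that
\begin{equation}\label{eq:energy}
    \int_0^T\E\bigl[q_\tau\one[\tau<\sigma_S]\bigr]\,d\tau\le L^2\mu_S .
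\end{equation}
If $X_0\ge L^2$, the left-hand side is zero.
Otherwise $Y=X_{\min(T,\sigma_S)}$ is at most $L^2$, since $X$ has no upward jumps.
By optional stopping, the left-hand side equals $\E[Y^2]-X_0^2\le L^2\,\E[Y]=L^2\mu_S$.

\paragraph{Step 2: Close pairs cause fluctuation.}
For $e,f\in S$, possibly equal, let
\[
    g_{ef}(\tau)=p_e(\tau)\,p_f(\tau)\Pr[e,f\in R_\tau\text{ and }\tau<\sigma_S].
\]
Then $\E[q_\tau\one[\tau<\sigma_S]]=\sum_{e,f\in S}d(e,f)\,g_{ef}(\tau)$.

Let $s\le\tau$.
The event in $g_{ef}(\tau)$ implies the event in $g_{ef}(s)$.
It also requires that no set containing $e$ or $f$ arrives in $(s,\tau]$.
The latter is independent of the past and has probability $\exp(-(\tau-s)(d(e)+d(f)-d(e,f)))$.
Since $p_e(\tau)=p_e(s)\exp((\tau-s)d(e))$, and likewise for $f$, we obtain
\begin{equation}\label{eq:back}
    g_{ef}(s)\ge g_{ef}(\tau)\exp(-(\tau-s)\,d(e,f)).
\end{equation}

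For $i=0,\dots,J$, let $u_i=(\Gamma+1)^i$ and $\tau_i=T-u_i$.
By~\eqref{eq:scales}, $\tau_i\ge0$.
Let $i<J$, and let $(e,f)$ be close for the choice $u=u_i$.
Then $(\tau_i-\tau_{i+1})\,d(e,f)=\Gamma u_i\,d(e,f)\ge1$, and integrating~\eqref{eq:back} gives
\[
    \int_{\tau_{i+1}}^{\tau_i}d(e,f)\,g_{ef}(s)\,ds\ge(1-\exp(-1))\,g_{ef}(\tau_i)\ge\tfrac12\,g_{ef}(\tau_i).
\]
Write $\kappa_S^{(i)}$ for the value of $\kappa_S$ when $u=u_i$.
The sum of $g_{ef}(\tau_i)$ over the close pairs in $S$ equals $\E[\kappa_S^{(i)}\one[\tau_i<\sigma_S]]$.
The intervals $(\tau_{i+1},\tau_i)$ are disjoint, so~\eqref{eq:energy} implies
\[
    \sum_{i=0}^{J-1}\E\bigl[\kappa_S^{(i)}\one[\tau_i<\sigma_S]\bigr]\le2L^2\mu_S .
\]

\paragraph{Step 3: Choosing the scale.}
Multiply the last inequality by $x_S$ and sum over $S$.
By averaging, some $i<J$ satisfies
\[
    \sum_Sx_S\,\E\bigl[\kappa_S^{(i)}\one[\tau_i<\sigma_S]\bigr]\le\frac{2L^2}J\sum_Sx_S\mu_S=\frac1{L^2r^2}\sum_Sx_S\mu_S .
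\]
Take $u=u_i$, so that $m_S=X_{\tau_i}$.
If $S$ is contaminated, then either $\sigma_S\le T$ or $\kappa_S^{(i)}\one[\tau_i<\sigma_S]>1/r^2$.
By~\eqref{eq:doob} and Markov's inequality, respectively, each case contributes at most $L^{-2}\sum_Sx_S\mu_S$.
\end{proof}

\subsection{Analysis of the final stage}
Throughout this subsection, we fix $u\in[1,T]$ and the outcome of the first stage.
All probabilities refer to the sample $\omega$ of the final stage, which has duration $u$.
All elements range over $R_{T-u}$, and $p_e=\exp(-u\,d(e))$.
We write $\pi^\omega$ for $\pi[Q]$, where $Q$ is the set of elements of $R_{T-u}$ that survive $\omega$.
Thus $\pi^\omega=\pi[R]$.

\begin{lemma}\label{lem:final}
For every outcome of the first stage,
\[
    \sum_Sx_S\,\E[\pi^\omega(S)]\le\sum_Sx_S\Bigl(1+\frac{2m_S}L+L\cdot\one[S\text{ is contaminated}]\Bigr).
\]
\end{lemma}

The proof rests on two claims about the following notions.

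\begin{definition}[Disturbing and promising elements]
An element $e$ \emph{disturbs} $f$ in $\omega$ if $\pi^\omega_f-\pi^{\omega^e}_f>\gamma$.
An element $e$ is \emph{promising} in $\omega$ if $\pi^{\omega^e}_e\ge1/L$.
For $S\in\cC$, let
\[
    \err_S=\sum_{\substack{e,f\in S\\(e,f)\text{ far}}}p_e\Pr[e\text{ disturbs }f\text{ in }\omega],
    \qquad
    \Lambda_S=\sum_{e\in S}p_e\,\one[e\text{ is promising in }\omega].
\]
\end{definition}

The first claim says that far elements rarely disturb each other.

\begin{claim}\label{clm:err}
$\displaystyle\sum_Sx_S\err_S\le\frac{8L^3r^2}\Gamma\sum_Sx_Sm_S$.
\end{claim}
\begin{proof}
Planting $e$ deletes $u\,d(e)$ sets in expectation, and the deleted sets cover all new survivors.
By Lemma~\ref{lem:stable}, $\E\|\pi^\omega-\pi^{\omega^e}\|^2\le2Lu\,d(e)$.
So $e$ disturbs at most $2Lu\,d(e)/\gamma^2$ elements in expectation.
A far pair has codegree below $1/(\Gamma u)$.
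Exchanging the order of summation,
\[
    \sum_Sx_S\err_S=\sum_ep_e\sum_{f:\,(e,f)\text{ far}}d(e,f)\Pr[e\text{ disturbs }f]
    \le\frac1{\Gamma u}\cdot\frac{2Lu}{\gamma^2}\sum_ep_e\,d(e).
\]
Finally, $\sum_ep_e\,d(e)=\sum_Sx_Sm_S$ and $1/\gamma^2=4L^2r^2$.
\end{proof}

The second claim says that a clean set with many promising elements forces disturbances.
Otherwise, we could plant $r$ of them together and violate the constraint of that set.

\begin{claim}\label{clm:tuples}
If $S$ is clean, then $\Pr[\Lambda_S\ge1]\le2(2r)^r\err_S$.
\end{claim}
\begin{proof}
Give each tuple $(e_1,\dots,e_r)$ of elements of $S$ the \emph{mass} $\prod_cp_{e_c}$.
Call a tuple \emph{separated} if its entries are pairwise far; in particular, they are then distinct.
Let $Z$ be the total mass of the separated tuples whose entries are all promising in $\omega$.
We bound $\E[Z]$ from both sides.

\paragraph{Lower bound.}
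The tuples of promising elements have total mass $\Lambda_S^r$.
Those with a close pair in two given positions have mass at most $\kappa_S\Lambda_S^{r-2}$.
Since $\kappa_S\le1/r^2$, the inequality $\Lambda_S\ge1$ implies
\[
    Z\ge\Lambda_S^{r-2}\Bigl(\Lambda_S^2-\binom r2\kappa_S\Bigr)\ge\frac12 .
\]
Hence $\E[Z]\ge\frac12\Pr[\Lambda_S\ge1]$.

\paragraph{Every counted tuple has a witness.}
Fix $\omega$ and a tuple counted in $Z$.
For a nonempty $B\subseteq[r]$, let $\omega^B$ be the result of planting $\{e_c:c\in B\}$.
Call $B$ \emph{preserved} if
\[
    \pi^{\omega^B}_{e_c}\ge\frac1L-|B|\gamma\qquad\text{for all }c\in B .
\]
The right-hand side is always at least $1/(2L)$.
Every singleton is preserved, because the entries are promising.
The set $[r]$ is not preserved, since otherwise $\pi^{\omega^{[r]}}(S)\ge r/(2L)>L$.

Let $A$ be a minimal nonempty set that is not preserved, so $|A|\ge2$.
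Choose $a\in A$ violating the inequality, choose any $b\in A\setminus\{a\}$, and let $B=A\setminus\{b\}$.
Then $B$ is preserved and $a\in B$.
It follows that the sample $\omega'=\omega^B$ has both of these properties:
\begin{itemize}
    \item[(P1)] $\pi^{\omega'}_{e_c}\ge1/(2L)$ for all $c\in B$;
    \item[(P2)] $e_b$ disturbs $e_a$ in $\omega'$.
\end{itemize}
For (P2), note that planting $e_b$ in $\omega^B$ gives $\omega^A$.
This takes the value of $e_a$ from at least $1/L-(|A|-1)\gamma$ to less than $1/L-|A|\gamma$.

In general, we call a triple $(B,a,b)$ with $a\in B$ and $b\notin B$ a \emph{witness} for a tuple if $\omega^B$ satisfies (P1) and (P2).
There are at most $2^rr^2$ such triples.

\paragraph{Upper bound.}
Fix a triple $(B,a,b)$.
Apply Lemma~\ref{lem:plant} to $\{e_c:c\in B\}$ for each separated tuple.
The expected mass of the separated tuples with this witness is then
\[
    \sum_{\text{separated}}\ \prod_{c\in[r]}p_{e_c}\Pr[\omega^B\text{ satisfies (P1), (P2)}]
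    \le\E\Bigl[\sum_{\text{separated}}\ \prod_{c\notin B}p_{e_c}\cdot\one[\omega\text{ satisfies (P1), (P2)}]\Bigr].
\]
On the right, we weaken separation to the requirement that $(e_b,e_a)$ is far.
We then fix $\omega$ and sum over the $r-2$ entries other than $e_a$ and $e_b$.
An index $c\notin B$ contributes a factor $m_S\le L^2\le r$.
An index $c\in B$ contributes the number of elements $e\in S$ with $\pi^\omega_e\ge1/(2L)$.
This number is at most $2L^2\le r$, because $\pi^\omega(S)\le L$.
The remaining sum over $e_a$ and $e_b$ has expectation at most $\err_S$.

Summing over all triples gives $\E[Z]\le2^rr^2\cdot r^{r-2}\err_S=(2r)^r\err_S$.
Together with the lower bound, this proves the claim.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:final}]
For a contaminated set we use $\pi^\omega(S)\le L$.

Let $S$ be clean.
It has $m_S$ survivors in expectation, so the elements with $\pi^\omega_e<1/L$ contribute at most $m_S/L$ to $\E[\pi^\omega(S)]$.
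Every other element is a survivor and contributes at most $1$.
By the equality case of Lemma~\ref{lem:plant},
\[
    \Pr[\pi^\omega_e\ge1/L]=p_e\Pr[e\text{ is promising in }\omega].
\]
So the expected number of these other elements is $\E[\Lambda_S]$.
Since $\Lambda_S\le m_S\le L^2$, we get
\[
    \E[\pi^\omega(S)]\le\frac{m_S}L+1+L^2\Pr[\Lambda_S\ge1].
\]
By Claims~\ref{clm:tuples} and~\ref{clm:err},
\[
    \sum_{S\text{ clean}}x_SL^2\Pr[\Lambda_S\ge1]
    \le\frac{16L^5r^2(2r)^r}{\Gamma}\sum_Sx_Sm_S
    =\frac{L^5}{2r^3}\sum_Sx_Sm_S\le\frac1L\sum_Sx_Sm_S .
\]
Adding up the contributions proves the lemma.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:core}}
Choose $u$ by Lemma~\ref{lem:contaminated}, and average Lemma~\ref{lem:final} over the first stage.
Since $\E[m_S]=\mu_S$,
\[
    \sum_Sx_S\,\E\bigl[\pi[R](S)\bigr]\le\sum_Sx_S\Bigl(1+\frac{2\mu_S}L\Bigr)+L\cdot\frac2{L^2}\sum_Sx_S\mu_S=\sum_Sx_S\Bigl(1+\frac{4\mu_S}L\Bigr).
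\]
The theorem now follows from Lemma~\ref{lem:relax}.\qed

\section{Boosting the greedy algorithm}\label{sec:boost}
We return to the weighted instance and apply Theorem~\ref{thm:core} to one weight class at a time.

\begin{lemma}\label{lem:residual}
Let $L\ge1000$ be an integer and let $T\ge\exp(L^{11})$.
In Algorithm~\ref{alg:main}, the expected weight of the sets bought by \Greedy{} is at most
\[
    \sum_{S\in\cF}w_Sx_S\Bigl(4+\frac{18\,|S|\exp(-T)}L\Bigr).
\]
\end{lemma}
\begin{proof}
Let $t_S=|S|\exp(-T)$.
Since $x$ is a fractional cover, $\E|S\cap R|\le t_S$.

Fix $\lambda>0$.
Call a set $S$ \emph{light} if $w_S\le\lambda$, \emph{medium} if $\lambda<w_S\le L\lambda$, and \emph{heavy} if $w_S>L\lambda$.
Let $V_\lambda$ consist of the elements $e$ for which the medium sets containing $e$ have total rate at least $1/2$.

\paragraph{Elements outside $V_\lambda$.}
By Lemma~\ref{lem:greedy}, no light set meets $U_\lambda$.
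Hence, for each $e\in U_\lambda\setminus V_\lambda$, the heavy sets containing $e$ have total rate more than $1/2$.
As $U_\lambda\subseteq R$, this gives
\[
    \E|U_\lambda\setminus V_\lambda|\le2\sum_{S\text{ heavy}}x_S\,\E|S\cap R|\le2\sum_{S\text{ heavy}}x_St_S .
\]

\paragraph{Elements of $V_\lambda$.}
Condition on the arrivals of the light and heavy sets.
Let $W$ consist of the elements of $V_\lambda$ that survive these arrivals, and let $\cC$ be the family of medium sets restricted to $W$.
Every element of $W$ has degree at least $1/2$ in $\cC$.
The medium sets arrive independently of the conditioning, and the elements of $W$ that survive them form the set $R\cap V_\lambda$.
By Lemma~\ref{lem:greedy}, $U_\lambda\cap V_\lambda$ is an $L$-sparse subset of this set.
We apply Theorem~\ref{thm:core} and then remove the conditioning.
The bound of that theorem is linear in the numbers $\mu_S$, so
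\[
    \E|U_\lambda\cap V_\lambda|\le\sum_{S\text{ medium}}x_S\Bigl(4+\frac{16t_S}L\Bigr).
\]

\paragraph{Integrating over the price.}
A set $S$ is heavy for $\lambda\in(0,w_S/L)$ and medium for $\lambda\in[w_S/L,w_S)$.
By Lemma~\ref{lem:greedy}, the expected weight bought by \Greedy{} is therefore
\[
    \int_0^\infty\E|U_\lambda|\,d\lambda\le\sum_Sx_S\Bigl(\frac{w_S}L\cdot2t_S+w_S\Bigl(4+\frac{16t_S}L\Bigr)\Bigr).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $k_0$ large enough, we have $L\ge1000$, $\ln L\ge\frac1{11}\ln\ln\ln k-1$, and $T\ge\frac12\ln k$.
In particular, $\ln T\ge\ln\ln k-1\ge L^{11}$, so Lemma~\ref{lem:residual} applies.

The first line of Algorithm~\ref{alg:main} buys $S$ with probability at most $Tx_S$.
Its expected cost is thus at most $T\cdot\cost(x)$.
Since $\exp(-T)=L/k$, the expected cost of \Greedy{} is at most
\[
    4\cost(x)+\frac{18}k\sum_Sw_Sx_S|S|\le22\cost(x).
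\]
The total is at most $(\ln k-\ln L+22)\cost(x)$, which gives the claimed bound.
\end{proof}

\section{Applications}\label{sec:applications}
Let $\rho(k)=\ln k-\frac1{11}\ln\ln\ln k+23$.

\begin{corollary}[Integrality gap and approximation]
For $k\ge k_0$, the standard linear program for weighted $k$-set cover has integrality gap at most $\rho(k)$.
Moreover, a randomized polynomial-time algorithm finds, with probability at least $1-1/n$, a cover whose weight is at most $\rho(k)+1$ times the fractional optimum.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:main} to an optimal fractional cover.
Some outcome is at least as good as the expectation, which gives the first statement.
By Markov's inequality, one run attains the ratio $\rho(k)+1$ with probability at least $1/(\rho(k)+1)$.
It suffices to return the best of $O(\log k\log n)$ independent runs.
\end{proof}

Theorem~\ref{thm:main} needs only a bound on the average set size.
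This lets us improve the classical bound $n(\ln(\delta+1)+1)/(\delta+1)$ on the domination number~\cite{Arn74,Lov75,AS16}.

\begin{corollary}[Domination]
Every $n$-vertex graph of minimum degree $\delta\ge k_0$ has a dominating set of size at most $n\cdot\rho(\delta+1)/(\delta+1)$.
\end{corollary}
\begin{proof}
For each vertex $v$, choose a subset $N_v$ of its closed neighborhood with $|N_v|=\delta+1$.
For each vertex $z$, create a unit-weight set $S_z=\{v:z\in N_v\}$.
A cover by these sets yields a dominating set.
Setting $x_{S_z}=1/(\delta+1)$ for all $z$ gives a fractional cover of cost $n/(\delta+1)$.
The sets $S_z$ have average size $\delta+1$, so Theorem~\ref{thm:main} applies with $k=\delta+1$.
\end{proof}

\appendix
\section{Tightness of the analysis (Proof of Theorem~\ref{thm:tight})}\label{sec:tight}
We use Chernoff bounds and Harris's inequality~\cite{AS16}.
The latter states that under a product measure on $\{0,1\}^n$, conditioning on a decreasing event does not raise the probability of an increasing event.

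\paragraph{The instance.}
Let $\ell=\ln k$, $p=\ell^{-2}$, $m=\lceil\ell^6\rceil$, and $n=\lfloor k/(2p)\rfloor$.
Create $m$ unit-weight sets, and put each of the $n$ elements into each set independently with probability $p$.
Let $\cG$ be the event that every set has at most $k$ elements and every element lies in at least $(1-1/\ell)pm$ sets.
By Chernoff bounds, $\cG$ fails with probability at most $m\exp(-k/6)+n\exp(-\ell^2/2)=o(1/\ell)$.

Let $x_S=1/((1-1/\ell)pm)$ for all $S$.
Then $\cost(x)=1/((1-1/\ell)p)$, and $x$ is a fractional cover whenever $\cG$ holds.
If $\cG$ fails, we let \Greedy{} stop once no set covers a new element.

\paragraph{No purchase covers many elements.}
List the purchases in order, starting with the sampled sets in the order of their indices.
Let $n_s$ be the number of uncovered elements after $s$ purchases.
Write $\nu_s=pn_s$ and $\beta=16\ln m$.

Condition on the sampled indices, which are independent of the instance, and on the indices and contents of the first $s$ purchases.
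For a set $S$ that is not among these purchases, the conditioning says only that $S$ lost each greedy step so far.
This is a decreasing event in the contents of $S$, and it involves no other unpurchased set.
By Harris's inequality, the number of uncovered elements in $S$ is stochastically dominated by a binomial variable with parameters $n_s$ and $p$.
If $\nu_s\ge\beta$, this number exceeds $\nu_s(1+\sqrt{\beta/\nu_s})$ with probability at most $\exp(-\beta/3)\le m^{-5}$.
We take a union bound over $S$ and $s$.
With probability at least $1-m^{-3}$, every purchase made while $\nu_s\ge\beta$ satisfies
\begin{equation}\label{eq:slow}
    \nu_{s+1}\ge\nu_s\Bigl(1-p\bigl(1+\sqrt{\beta/\nu_s}\bigr)\Bigr)\ge(1-2p)\,\nu_s .
\end{equation}

\paragraph{Counting the purchases.}
Suppose that $\cG$ and~\eqref{eq:slow} hold, so $\nu_s$ eventually reaches zero.
Let
\[
    A=\lfloor\ln(\nu_0/\beta)\rfloor=\ln k-\ln\ln\ln k-O(1),
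\]
and note that $A\le\ell$.
Fix $a\in\{0,\dots,A-1\}$.
When $\ln(\nu_s/\beta)$ first drops below $a+1$, it is at least $a+1-3p$.
While it stays in $[a,a+1)$, each purchase lowers it by at most $p(1+\exp(-a/2))(1+2p)$.
Here we used~\eqref{eq:slow} and the inequality $-\ln(1-y)\le y(1+y)$ for $0\le y\le1/2$.
The number of purchases made in this range is therefore at least
\[
    \frac{1-3p}{p(1+\exp(-a/2))(1+2p)}\ge\frac{1-5p-\exp(-a/2)}p .
\]
We have $5pA\le1$ and $\sum_{a\ge0}\exp(-a/2)<3$.
Summing over $a$, the algorithm buys at least $(A-4)/p=(A-4)(1-1/\ell)\cost(x)$ sets.

The event $\cG$ and~\eqref{eq:slow} hold together with probability at least $1-1/\ell$.
By averaging, some instance satisfying $\cG$ has expected output weight at least $(1-1/\ell)^2(A-4)\cost(x)\ge(A-6)\cost(x)$.\qed

\end{document}
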